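\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
For each $\varepsilon>0$ we construct explicit functions $f:\Z/N\Z\to\{\pm1\}$ such that the sum of $f(a+b)$ over $a\in A$, $b\in B$ has a power saving for all sets $A,B$ with at least $N^{\varepsilon}$ elements. This is the property that the Paley graph conjecture predicts for the Legendre symbol.

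The construction also works on every vector space over a finite field. It gives extractors for sumset sources of any constant entropy rate, with exponentially small error and linear output length. The main step is a bilinear estimate for one polynomial of bounded degree, with a saving that is uniform in the characteristic.
\end{abstract}

\title{Explicit functions with the Paley property on cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Many properties of a random function are hard to verify for any function that one can write down. A well-known example is cancellation along sumsets. Number theorists have studied this problem for one particular function, the Legendre symbol. In the theory of randomness extraction one asks instead for any efficiently computable function that works.

Consider first the Legendre symbol $\chi$ modulo a prime $p$. The Paley graph conjecture asserts that for each $\varepsilon>0$ there is $\delta>0$ with
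\begin{equation}\label{eq:paley}
\sum_{a\in A}\sum_{b\in B}\chi(a+b)\ll_\varepsilon p^{-\delta}|A||B|
\end{equation}
whenever $|A|,|B|\geq p^{\varepsilon}$. Cauchy's inequality proves this for $\varepsilon>1/2$. Karatsuba \cite{Ka} showed that one set may be as small as $p^\varepsilon$ if the other exceeds $p^{1/2+\varepsilon}$. For sets of equal size, the weaker statement that $\chi$ is not constant on $A+B$ has only recently been pushed below the square root, to the exponent $2/5$ \cite{Sq}. A random function does satisfy \eqref{eq:paley}; see Mrazovi\'c \cite{M}.

There is a parallel line of work in which $\chi(a+b)$ is replaced by an explicit function of two separate variables $a,b\in\{1,\dots,N\}$, called a two-source extractor. Chor and Goldreich \cite{CG} obtained a power saving for $\varepsilon>1/2$. Bourgain \cite{B1} went slightly below $1/2$, and Lewko \cite{Le1} reached $\varepsilon>4/9$. Chattopadhyay and Zuckerman \cite{CZ} treated far smaller sets, but saved only a power of $\log N$. Very recently Li \cite{Li2} and Lewko \cite{Le2} obtained a power saving for every $\varepsilon>0$; see also \cite{LE} for further low-error constructions.

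Requiring the function to depend only on $a+b$ makes the problem harder, since the function cannot see the two summands separately. Chattopadhyay and Li \cite{CLi} introduced such sumset sources as a common generalization of independent, affine, interleaved and small-space sources. On $\F_2^m$, Chattopadhyay and Liao \cite{CLiao} handled two very small summands with a saving of a power of $m$, and Li \cite{Li1} reached sets of size polynomial in $m$ with a constant error. Random polynomials of low degree were studied in \cite{AGMR}. Lewko's work \cite{Le2} concerns the moment curve in extensions of prime degree of a fixed large prime field. As $(a+b)^k$ is bilinear in the powers of $a$ and of $b$, it bears on sums in those fields as well, with a saving that depends on the characteristic. On cyclic groups, the setting of \eqref{eq:paley}, we know of no earlier explicit function with a power saving for any $\varepsilon<1/2$.

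Throughout, $0<\varepsilon<1$ is fixed and implied constants depend at most on $\varepsilon$. A family of functions on groups of order $N$ is \emph{explicit} if one deterministic algorithm evaluates them in time polynomial in $\log N$.

\begin{theorem}\label{thm:cyclic}
There are $\delta=\delta(\varepsilon)>0$ and explicit functions $f:\Z/N\Z\to\{\pm1\}$, one for each $N$, such that
\begin{equation}
\sum_{a\in A}\sum_{b\in B}f(a+b)\ll N^{-\delta}|A||B|
\end{equation}
for all $A,B\subseteq\Z/N\Z$ with $|A|,|B|\geq N^{\varepsilon}$.
\end{theorem}
Remarks. Joining $a$ to $b$ when $f(a+b)=1$ gives an explicit Cayley sum graph in which any two sets of $N^\varepsilon$ vertices have edge density $1/2+O(N^{-\delta})$. Our $f$ is not a character, and the conjecture \eqref{eq:paley} itself remains open. The exponent $\delta$ is effective but extremely small.

Theorem \ref{thm:cyclic} is a special case of the next result, in which groups are given as products of cyclic groups.

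\begin{theorem}\label{thm:extractor}
There are $c,\delta>0$, depending only on $\varepsilon$, with the following property. Let $G$ be a group of order $N$ which is either
\begin{enumerate}
\item[(a)] a product of at most $c\log N$ cyclic groups, or
\item[(b)] a vector space $\F_p^m$, with $p$ any prime.
\end{enumerate}
Then there is an explicit map $\mathrm{Ext}:G\to\{0,1\}^{\lfloor\delta\log_2N\rfloor}$ such that $\mathrm{Ext}(a+b)$ is within statistical distance $O(N^{-\delta})$ of uniform whenever $a$ and $b$ are independent and uniformly distributed on sets of at least $N^\varepsilon$ elements.
\end{theorem}
Remarks. For $G=\F_2^m$ this is a sumset extractor for entropy $\varepsilon m$, with error $2^{-\Omega(m)}$ and $\Omega(m)$ output bits. Apart from the implied constants, neither quantity can be improved. Some abelian groups, such as $(\Z/6\Z)^m$, are not covered.

Both theorems come from an exponential sum estimate. Call a finite field $\F$ of order $q$ \emph{admissible} if each of its proper subfields has at most $q^{\varepsilon/100}$ elements. Prime fields are admissible, as are their extensions of large prime degree.

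\begin{theorem}\label{thm:poly}
There are an integer $n$ and a number $\delta>0$, depending only on $\varepsilon$, such that the following holds for every admissible field $\F$ of sufficiently large order $q$. Let $F\in\F[s_1,\dots,s_n]$ be the polynomial \eqref{eq:F}, which has degree $O(1)$. Then
\begin{equation}\label{eq:main}
\sum_{x\in X}\sum_{y\in Y}\alpha_x\beta_y\,\psi(F(x+y))\ll q^{-\delta}|X||Y|
\end{equation}
for every nontrivial additive character $\psi$ of $\F$, all $X,Y\subseteq\F^n$ with $|X|,|Y|\geq q^{\varepsilon n}$, and all coefficients with $|\alpha_x|,|\beta_y|\leq1$.
\end{theorem}
Remarks. The uniformity of $\delta$ in the characteristic is what leads to Theorem \ref{thm:cyclic}. We write residues modulo $N$ in a prime base of size about $\log N$, and the carries then cost only $N^{o(1)}$.

Here is an outline of the proof. An incidence theorem supplies a bounded list of polynomials $R_\lambda$. After a subdivision of $X$ and $Y$, some product $R_\lambda R_\mu$ takes the form $u(x)u'(y)$ at $x+y$, with $u$ and $u'$ each spread over at least $q^{4/5}$ values. This product alone would give cancellation. However, the pair $(\lambda,\mu)$ depends on the sets, and if we add up all the products then the wrong ones may cancel the right one.

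We therefore multiply each product by high powers of several linear forms $\ell$. The matrix $(\ell(x)+\ell(y))^{d-1}$ has rank $d$ when $\ell$ takes many values on both sets, but it has rank at most one when $x$ or $y$ is confined to a coset of $\ker\ell$. In applying H\"older's inequality we may decide which forms to hold fixed at each stage. In this way we can arrange that one term has much larger rank than all the others together. There is enough freedom in the choice of that term for its indices to encode the desired pair $(\lambda,\mu)$.

Several ingredients have earlier sources. The $R_\lambda$ are a polynomial version of the somewhere condensers of Barak, Kindler, Shaltiel, Sudakov and Wigderson \cite{BKSSW} and Raz \cite{R}, built from incidences as in Zuckerman \cite{Z}. The idea of passing to subsets so that a construction selects a desired candidate comes from the challenge--response method of \cite{BKSSW}. Sums of monomials of separated degrees occur in Bourgain's affine extractor \cite{B2}, and H\"older's inequality followed by Parseval's identity is the method of \cite{B1}.

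\section{Preliminaries}
In Sections 2 and 3, $\F$ is admissible and $q$ is large in terms of $\varepsilon$. We put $\kappa=\varepsilon/20$ and write $\E$ for an average.

\subsection{Bilinear \& Incidence Bounds}

\begin{lemma}\label{lem:parseval}
Let $\nu,\nu':\F^k\to[0,\theta]$ each have sum at most $1$. Then
\[
\Big|\sum_{v,v'}\nu(v)\nu'(v')\psi(v\cdot v')\Big|\leq q^{k/2}\theta.
\]
\end{lemma}
\begin{proof}
Cauchy's inequality and Parseval's identity give the bound $q^{k/2}\|\nu\|_2\|\nu'\|_2$, and both norms are at most $\theta^{1/2}$.
\end{proof}

\begin{lemma}[Vinh \cite{V}]\label{lem:vinh}
Over any field of order $Q$, the number of incidences between a set $\CP$ of points and a set $\CL$ of lines in the plane differs from $|\CP||\CL|/Q$ by at most $(Q|\CP||\CL|)^{1/2}$.
\end{lemma}
\begin{proof}
Each point lies on $Q+1$ of the $Q^2+Q$ lines, and two distinct points lie on one. Summing over all lines $l$, we find
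\[
\sum_l\big(|\CP\cap l|-|\CP|/Q\big)^2=Q|\CP|-|\CP|^2/Q.
\]
Now apply Cauchy's inequality.
\end{proof}

The following consequence is familiar from the work of Hart and Iosevich \cite{HI}.

\begin{lemma}\label{lem:cover}
Let $P$ be prime, and let $A_1,\dots,A_4\subseteq\F_P^\times$ each have $g$ elements, where $g^4>P^3$. Then every $\lambda\in\F_P^\times$ equals $a_1a_2+a_3a_4$ for some $a_i\in A_i$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:vinh} to the $g^2$ points $(a_1,a_3)$ and the $g^2$ distinct lines $a_2x+a_4y=\lambda$. There are at least $g^4/P-P^{1/2}g^2>0$ incidences.
\end{proof}

The one deep result that we need is the incidence theorem of Bourgain, Katz and Tao \cite{BKT}, in the form given by Jones for general finite fields. Put $c_0=1/6419$.

\begin{lemma}[Jones \cite{J}]\label{lem:jones}
Let $t\leq q^{1/2}$ be a positive integer such that every proper subfield of $\F$ has at most $t^{1/2}$ elements. If $A_1,\dots,A_4\subseteq\F$ each have at most $t$ elements, then $a_1a_2+a_3=a_4$ has $O(t^{3-c_0})$ solutions with $a_i\in A_i$.
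\end{lemma}
\begin{remark}
The main theorem of \cite{J} gives $O(k^{3/2-1/12838})$ incidences between $k$ points and $k$ lines, under the following hypothesis. Let $A$ be the set of first coordinates of the points, and let $\lambda$ be a certain absolute constant times $k^{2560/6419}$. For each subfield $\F'$, the set $A$ must have at most $\max(\lambda,|\F'|^{1/2})$ elements in any affine copy of $\F'$. If $|\F'|\geq\lambda$, it must also meet fewer than half that many translates of $\F'$.

To deduce the lemma, enlarge the $A_i$ to size $t$, and take the points $(a_2,a_4)$ and the lines $y=a_1x+a_3$. We may assume that $t$ is large. Proper subfields then have fewer than $\lambda$ elements, so they impose no condition. The conditions for $\F'=\F$ hold because $t\leq q^{1/2}$.
\end{remark}

\begin{lemma}\label{lem:triples}
Put $\omega=c_0\kappa/30$. Suppose $\kappa/2\leq\sigma\leq9/10$ and $S\subseteq\F$ has $|S|\leq q^\sigma$. Then the set $T=\{(a,b,c)\in S^3:ab+c\in S\}$ satisfies $|T|\leq q^{3(\sigma-2\omega)}$.
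\end{lemma}
\begin{proof}
If $\sigma\leq1/2$, Lemma \ref{lem:jones} with $t=\lfloor q^\sigma\rfloor$ gives $|T|\ll q^{3\sigma-c_0\kappa/2}$. Otherwise write $\sigma=1/2+\eta$. If $\eta\leq c_0/4$, split $S$ into $O(q^\eta)$ sets of size at most $q^{1/2}$ and apply Lemma \ref{lem:jones} to each quadruple of them. This gives
\[
|T|\ll q^{4\eta+3/2-c_0/2}\leq q^{3\sigma-c_0/4}.
\]
If $\eta>c_0/4$, Lemma \ref{lem:vinh} gives $|T|\leq q^{4\sigma-1}+q^{2\sigma+1/2}\ll q^{3\sigma-c_0/4}$. In each case the saving in the exponent exceeds $6\omega$, and $q$ is large.
\end{proof}

\subsection{Condensing Polynomials}

\begin{lemma}\label{lem:condenser}
There are an integer $L$ and a finite set $\CR\subset\Z[u_1,\dots,u_L]$, depending only on $\varepsilon$, such that every $S\subseteq\F$ with $|S|\leq q^{9/10}$ satisfies
\[
\#\{\mathbf u\in\F^L:R(\mathbf u)\in S\text{ for all }R\in\CR\}\ll q^{\kappa L}.
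\]
\end{lemma}
\begin{proof}
Say that $(L,\CR)$ has quality $(\sigma,\tau)$ if this count is $O(q^{\tau L})$ whenever $|S|\leq q^\sigma$. The pair $(1,\{u_1\})$ has quality $(\kappa/2,\kappa/2)$. Let $M\geq3$ and $\kappa/2\leq\sigma\leq9/10$. From a pair of quality $(\sigma-\omega,\tau)$ we shall build one of quality $(\sigma,\tau+2/M)$. The lemma follows after at most $\lceil1/\omega\rceil$ steps, on taking $M\geq4\lceil1/\omega\rceil/\kappa$.

Use $ML$ variables, arranged in groups $\mathbf u_1,\dots,\mathbf u_M$ of length $L$. The new set consists of all the polynomials
\[
R(\mathbf u_i)\quad(1\leq i\leq M),\qquad R(\mathbf u_i)R'(\mathbf u_j)+R''(\mathbf u_k)\quad(i<j<k),
\]
with $R,R',R''\in\CR$. Let $|S|\leq q^\sigma$ and $Z=q^{\sigma-2\omega}$. The set $T$ of Lemma \ref{lem:triples} has at most $Z^3$ elements.

Let $S_1$ be the set of $a$ that begin more than $Z^2$ triples of $T$. For $a\notin S_1$, let $S_2(a)$ be the set of $b$ such that $(a,b)$ begins more than $Z$ triples. For $a\notin S_1$ and $b\notin S_2(a)$, put $S_3(a,b)=\{c:(a,b,c)\in T\}$. In all other cases take these sets to be empty. Each has at most $Z$ elements, and
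\begin{equation}\label{eq:trichotomy}
(a,b,c)\in T\quad\Longrightarrow\quad a\in S_1\ \text{ or }\ b\in S_2(a)\ \text{ or }\ c\in S_3(a,b).
\end{equation}

Suppose that all the new polynomials take values in $S$ at $(\mathbf u_1,\dots,\mathbf u_M)$. Let $S^{(i)}$ be the union of $S_1$ and all the sets $S_2(a)$ and $S_3(a,b)$, where $a,b$ run over the values $R(\mathbf u_j)$ with $R\in\CR$ and $j<i$. This set depends only on $\mathbf u_1,\dots,\mathbf u_{i-1}$. It has $O(Z)$ elements, hence at most $q^{\sigma-\omega}$.

Call $i$ free if $R(\mathbf u_i)\notin S^{(i)}$ for some $R\in\CR$. Three free indices would produce a triple in $T$ violating \eqref{eq:trichotomy}. So we may fix a pair of indices containing all the free ones, and choose $\mathbf u_1,\mathbf u_2,\dots$ in turn. For each index outside the pair there are $O(q^{\tau L})$ choices. The total count is $O(q^{2L+\tau ML})$, as required.
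\end{proof}

\subsection{Entropy and Sampling Lemmas}
Let $\Lambda$ be a list of $O(1)$ linear forms on $\F^n$, and let $X\subseteq\F^n$ be nonempty.

\begin{definition}
For $I\subseteq\Lambda$, the \emph{$I$-cell} of $x\in X$ is the set $X_I(x)$ of points of $X$ at which each form in $I$ has the same value as at $x$. Put
\[
h_x(I)=\log_q\frac{|X|}{|X_I(x)|},\qquad h_x(J\,|\,I)=h_x(I\cup J)-h_x(I).
\]
\end{definition}
Thus $q^{-h_x(J|I)}$ is the probability that a random point of $X_I(x)$ agrees with $x$ on $J$. The function $h_x$ is increasing, and $h_x(I)=\log_q|X|$ if $I$ contains $n$ independent forms.

\begin{lemma}\label{lem:typical}
All but $O(|X|/q)$ points $x\in X$ satisfy
\begin{equation}\label{eq:typical}
h_x(J\,|\,I)\leq|J|+1,\qquad h_x(J_1\cup\dots\cup J_k\,|\,I)\leq1+\sum_{i=1}^kh_x(J_i\,|\,I)
\end{equation}
for all $I,J\subseteq\Lambda$ and all disjoint nonempty $J_1,\dots,J_k\subseteq\Lambda$.
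\end{lemma}
\begin{proof}
There are $O(1)$ inequalities, so it suffices to treat each one inside a single $I$-cell. The values of $J$ that violate the first have probability less than $q^{-|J|-1}$ each, hence at most $1/q$ in total. A joint value of $J_1,\dots,J_k$ that violates the second has probability less than $1/q$ times the product of its marginal probabilities. These products sum to $1$.
\end{proof}
We call the points satisfying \eqref{eq:typical} \emph{typical}.

Next let $d_1,\dots,d_8$ be positive integers with product $D$. Consider the rooted tree of depth $8$ in which each vertex at depth $j-1$ has $d_j$ children. It has $D$ leaves.

\begin{definition}\label{def:tree}
Let $\Omega$ be a finite set with partitions $\CP_1,\dots,\CP_8$, each refining the previous one. Assign to the root the set $\Omega$. Independently, assign to each vertex at depth $j$ the cell of $\CP_j$ that contains a uniformly random point of its parent's set. Finally, at each leaf $i$ choose two independent uniform points $x_i^+,x_i^-$ of its cell. We call the result a \emph{tree sample}.
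\end{definition}

\begin{lemma}\label{lem:holder}
For every $\phi:\Omega\to\mathbb C$ we have
\[
|\E_{x\in\Omega}\phi(x)|^{2D}\leq\E\prod_i\phi(x_i^+)\overline{\phi(x_i^-)},
\]
where the right side is an average over tree samples.
\end{lemma}
\begin{proof}
Let $v_j(C)$ be the average of the product over the leaves below a vertex at depth $j$, given that this vertex has the set $C$. Then $v_8(C)=|\E_{x\in C}\phi(x)|^2$. Also $v_{j-1}(C)=(\E\,v_j(C'))^{d_j}$, where $C'$ is the cell of a child. Jensen's inequality and downward induction show that $v_j(C)\geq|\E_{x\in C}\phi(x)|^{2d_{j+1}\cdots d_8}$. Take $j=0$.
\end{proof}

\begin{lemma}\label{lem:vandermonde}
Label the non-root vertices by elements of $\F$ so that siblings have distinct labels. Let $z_j(i)$ be the label at depth $j$ on the path to the leaf $i$. Then the $D\times D$ matrix $\big(\prod_jz_j(i)^{e_j}\big)$, with rows indexed by the leaves and columns by $0\leq e_j<d_j$, is invertible.
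\end{lemma}
\begin{proof}
Suppose a polynomial of degree less than $d_j$ in each $z_j$ vanishes at all the leaves. Below a given vertex at depth $7$, the variables $z_1,\dots,z_7$ are fixed and $z_8$ takes $d_8$ distinct values. So the coefficient of each power of $z_8$ vanishes at every vertex at depth $7$. Repeating this argument up the tree shows that the polynomial is zero.
\end{proof}

\section{Proof of Theorem \ref{thm:poly}}

\subsection{The Polynomial}
Take $L$ and $\CR$ from Lemma \ref{lem:condenser}. Let $n$ be a large multiple of $H^2L$, where
\[
H=\lceil100/\varepsilon\rceil,\qquad\text{and put}\qquad\gamma=\frac{\varepsilon}{16H^2},\qquad g=\lfloor\gamma n/8\rfloor.
\]
Let $P$ be the least prime exceeding $2|\CR|n$. Since $P\leq4|\CR|n$, we can fix $n$ in terms of $\varepsilon$ so that
\begin{equation}\label{eq:nlarge}
\varepsilon n\geq100H^2,\qquad g^4>P^3.
\end{equation}

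Divide the coordinates of $s\in\F^n$ into consecutive \emph{chunks} of length $L$, and write $s_V$ for the part of $s$ in the chunk $V$. Let $R_1,\dots,R_{P-1}$ list all the polynomials $R(s_V)$, with $R\in\CR$ and $V$ a chunk, repetitions being allowed. Put $R_0=0$, and read the subscripts modulo $P$.

Choose distinct $\theta_1,\dots,\theta_{2n}\in\F$ and set $\ell_a(s)=\sum_{i=1}^n\theta_a^{i-1}s_i$. Any $n$ of these $2n$ forms are linearly independent. Let $\Lambda$ be the list made up of the $\ell_a$ and the $n$ coordinates.

Let $\Delta$ be the largest degree in $\CR$, and let $\rho$ be the number of monomials of degree at most $2\Delta$ in $n$ variables. Put $K_0=(10\rho(2n)^8)^4$. If the characteristic of $\F$ exceeds $K_0^{20^{16n}}$, take $K=K_0$. Otherwise let $K$ be the least power of the characteristic with $K\geq K_0$. In either case $K\ll1$. Define
\[
d(j,a)=K^{20^{2nj-a}}\qquad(1\leq j\leq8,\ 1\leq a\leq2n).
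\]
These numbers satisfy $d(j,a)\geq K$ and
\begin{equation}\label{eq:gap}
d(k,b)\leq d(j,a)^{1/20}\qquad\text{if $k<j$, or if $k=j$ and $b>a$.}
\end{equation}
For $d=d(j,a)$, all the coefficients of $(1+T)^{d-1}$ are nonzero in $\F$. Indeed, either $d$ is less than the characteristic, or $d$ is a power of it and $(1+T)^{d-1}=(1+T^d)/(1+T)$. Our polynomial is
\begin{equation}\label{eq:F}
F=\sum_{\mathbf a\in\{1,\dots,2n\}^8}F_{\mathbf a},\qquad
F_{\mathbf a}=R_{a_1a_2+a_3a_4}\,R_{a_5a_6+a_7a_8}\prod_{j=1}^8\ell_{a_j}^{\,d(j,a_j)-1}.
\end{equation}

\subsection{Live Indices}
Fix $X$ and $Y$ as in the theorem, and define $h_y$ with respect to $Y$. By Lemma \ref{lem:typical}, the pairs containing an atypical point contribute $O(|X||Y|/q)$ to \eqref{eq:main}. Sort the typical points of $X$ into $O(1)$ classes, according to which of the inequalities
\[
h_x(J\,|\,I)\geq\gamma,\qquad h_x(J\,|\,I)\geq2\kappa L\qquad(I,J\subseteq\Lambda)
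\]
they satisfy. Do the same for $Y$. Cells will always be formed in the full sets $X$ and $Y$.

\begin{lemma}\label{lem:live}
For each pair of classes $X',Y'$ there are chunks $V,W$, a set $\CG\subseteq\{1,\dots,2n\}$ of size $8g$, and chains of subsets of $\Lambda$,
\[
I_1\subseteq\dots\subseteq I_{2n+1}=I^*,\qquad J_1\subseteq\dots\subseteq J_{2n+1}=J^*,
\]
such that the following hold for all $x\in X'$, $y\in Y'$ and $a\in\CG$.
\begin{enumerate}
\item $W\subseteq I_1$ and $V\subseteq J_1$.
\item $\ell_a\in I_{a+1}\cap J_{a+1}$, and $\ell_b\in I_a\cup J_a$ for every $b<a$.
\item $h_x(\ell_a\,|\,I_a)\geq\gamma$ and $h_y(\ell_a\,|\,J_a)\geq\gamma$.
\item $h_x(V\,|\,I^*)\geq2\kappa L$ and $h_y(W\,|\,J^*)\geq2\kappa L$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the definition of the classes, it is enough to treat one pair $x\in X'$, $y\in Y'$. We use \eqref{eq:typical} and \eqref{eq:nlarge} throughout.

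Divide the coordinates into $H$ consecutive large blocks of size $n/H$, and also into $H^2$ consecutive small blocks of size $n/H^2$. Each block is a union of chunks. The sum of $h_y$ over the large blocks is at least $\varepsilon n-1$, so some large block $U$ has $h_y(U)\geq\varepsilon n/(2H)$. Since $h_x(U)\leq n/H+1\leq\varepsilon n/50$, the sum of $h_x(\,\cdot\,|\,U)$ over the small blocks is at least $\varepsilon n/2$. Hence some small block $U'$ satisfies the first of the inequalities
\begin{equation}\label{eq:blocks}
h_x(U'\,|\,U)\geq\frac{\varepsilon n}{2H^2},\qquad h_y(U\,|\,U')\geq\frac{\varepsilon n}{4H}.
\end{equation}
The second holds because $h_y(U')\leq n/H^2+1$.

Put $I_1=U$ and $J_1=U'$. For $a=1,2,\dots$ we form $I_{a+1},J_{a+1}$ from $I_a,J_a$ as follows.
\begin{itemize}
\item If $h_x(\ell_a\,|\,I_a)<\gamma$, adjoin $\ell_a$ to $I_a$ only.
\item Otherwise, if $h_y(\ell_a\,|\,J_a)<\gamma$, adjoin $\ell_a$ to $J_a$ only.
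\item Otherwise, call $a$ \emph{live} and adjoin $\ell_a$ to both.
\end{itemize}
Stop when there are $8g$ live indices or the indices run out, and keep both chains constant from then on.

A live step raises each of $h_x(I_a)$ and $h_y(J_a)$ by at most $2$, and any other step raises them by at most $\gamma$. So the total rise in each is at most
\begin{equation}\label{eq:rise}
16g+2n\gamma\leq\frac{\varepsilon n}{4H^2}.
\end{equation}
Both quantities start at no more than $\varepsilon n/50$, so both stay below $\varepsilon n$. It follows that neither chain ever contains $n$ of the forms $\ell_a$, and so the indices do not run out. Let $\CG$ be the set of live indices. Then (2) and (3) hold.

By \eqref{eq:blocks} and \eqref{eq:rise}, we have $h_x(U'\,|\,I^*)\geq\varepsilon|U'|/4$ and $h_y(U\,|\,J^*)\geq\varepsilon|U|/5$. Splitting these blocks into chunks, we find $V\subseteq U'$ and $W\subseteq U$ for which $h_x(V\,|\,I^*)$ and $h_y(W\,|\,J^*)$ are at least $\varepsilon L/10=2\kappa L$. This gives (1) and (4).
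\end{proof}

\subsection{Selecting a Term}
Fix a pair of classes $X',Y'$ and the data of Lemma \ref{lem:live}. Fix also an $I_1$-cell $X_1$ of $X$ and a $J_1$-cell $Y_1$ of $Y$. By Lemma \ref{lem:live}(1), $x_W$ has a constant value $\xi$ on $X_1$, and $y_V$ has a constant value $\eta$ on $Y_1$.

For $R\in\CR$, say that $x\in X_1$ is \emph{light for $R$} if $R(x'_V+\eta)=R(x_V+\eta)$ for a proportion at most $q^{-4/5}$ of the points $x'$ in the $I^*$-cell of $x$. Define lightness for $y\in Y_1$ in the same way, using $R(\xi+y_W)$ and $J^*$.

\begin{lemma}\label{lem:light}
All but $O(q^{-\kappa L}|X_1|)$ points of $X'\cap X_1$ are light for some $R\in\CR$. The corresponding statement holds for $Y'\cap Y_1$.
\end{lemma}
\begin{proof}
Work in one $I^*$-cell, with the uniform measure. Let $S$ be the set of values that at least one of the functions $R(x_V+\eta)$ takes with probability greater than $q^{-4/5}$. Then $|S|\leq|\CR|q^{4/5}\leq q^{9/10}$. If $x$ is light for no $R$, then $R(x_V+\eta)\in S$ for every $R$. Lemma \ref{lem:condenser} leaves $O(q^{\kappa L})$ possibilities for $x_V$. By Lemma \ref{lem:live}(4), each one that occurs for a point of $X'$ has probability at most $q^{-2\kappa L}$. The argument for $Y$ is the same.
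\end{proof}

Discard these exceptional points, and divide the rest into $O(1)$ parts according to the first polynomial for which they are light. Fix two parts $X''$ and $Y''$, whose points are light for $R$ and $R'$ respectively. Put
\[
u(x)=R(x_V+\eta),\qquad u'(y)=R'(\xi+y_W).
\]
Choose $\lambda,\mu\in\F_P^\times$ with $R_\lambda(s)=R(s_V)$ and $R_\mu(s)=R'(s_W)$.

List $\CG$ in increasing order and cut it into eight runs of length $g$. By \eqref{eq:nlarge} and Lemma \ref{lem:cover}, we can choose $a_j$ from the $j$-th run so that
\[
a_1a_2+a_3a_4\equiv\lambda,\qquad a_5a_6+a_7a_8\equiv\mu\pmod P.
\]
In particular $a_1<\dots<a_8$. Write $d_j=d(j,a_j)$ and $D=d_1\cdots d_8$. On $X_1\times Y_1$ we then have
\begin{equation}\label{eq:selected}
F_{\mathbf a}(x+y)=u(x)u'(y)\prod_{j=1}^8\big(\ell_{a_j}(x)+\ell_{a_j}(y)\big)^{d_j-1}.
\end{equation}

Finally, fix an $I_{a_1}$-cell $X^\circ\subseteq X_1$ and a $J_{a_1}$-cell $Y^\circ\subseteq Y_1$, and put
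\[
\CB=\E_{x\in X^\circ}\E_{y\in Y^\circ}1_{X''}(x)1_{Y''}(y)\,\alpha_x\beta_y\,\psi(F(x+y)).
\]
Summing over all the cells, parts and classes, we see that the left side of \eqref{eq:main} is
\begin{equation}\label{eq:reduction}
\ll|X||Y|\big(q^{-1}+q^{-\kappa L}+\max|\CB|\big).
\end{equation}

\subsection{The Selected Term via H\"older}
Take a tree sample $\mathbf x$ from $X^\circ$, where $\CP_j$ is the partition into $I_{a_{j+1}}$-cells for $j\leq7$ and $\CP_8$ is the partition into $I^*$-cells. Take an independent tree sample $\mathbf y$ from $Y^\circ$, using the $J$'s in the same way. Let $1(\mathbf x)$ indicate that all the points $x_i^\pm$ lie in $X''$, and define $1(\mathbf y)$ similarly. For any $\F$-valued function $\Phi$ of two variables, write
\[
\Phi[\mathbf x,\mathbf y]=\sum_{i,k}\big(\Phi(x_i^+,y_k^+)-\Phi(x_i^-,y_k^+)-\Phi(x_i^+,y_k^-)+\Phi(x_i^-,y_k^-)\big),
\]
where $i$ and $k$ run over the leaves. We regard $F$ and each $F_{\mathbf b}$ as functions of two variables by evaluating them at $x+y$.

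\begin{lemma}\label{lem:moment}
We have $|\CB|^{4D^2}\leq\E_{\mathbf x,\mathbf y}1(\mathbf x)1(\mathbf y)\,\psi(F[\mathbf x,\mathbf y])$.
\end{lemma}
\begin{proof}
Apply Jensen's inequality, and then Lemma \ref{lem:holder} for each fixed $y$. After an interchange of averages this gives
\begin{align*}
|\CB|^{2D}&\leq\E_y1_{Y''}(y)\big|\E_x1_{X''}(x)\alpha_x\psi(F(x+y))\big|^{2D}\\
&\leq\E_{\mathbf x}1(\mathbf x)\Big|\E_y1_{Y''}(y)\,\psi\Big(\sum_i\big(F(x_i^++y)-F(x_i^-+y)\big)\Big)\Big|.
\end{align*}
Raise this to the power $2D$, use Jensen's inequality in $\mathbf x$, and apply Lemma \ref{lem:holder} to the average over $y$.
\end{proof}

By Lemma \ref{lem:live}(2), the form $\ell_{a_j}$ is constant on the cell of each vertex at depth $j$, in either tree. Label the vertex by this value. Call a system of cells \emph{separated} if siblings always have distinct labels.

\begin{lemma}\label{lem:separated}
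The probability that $1(\mathbf x)=1$ and the cells of $\mathbf x$ are not separated is $O(q^{-\gamma})$. The same holds for $\mathbf y$.
\end{lemma}
\begin{proof}
The parent of a vertex at depth $j$ carries an $I_{a_j}$-cell. If $1(\mathbf x)=1$, then every cell in the tree meets $X'$. By Lemma \ref{lem:live}(3), each label is then a value that has probability at most $q^{-\gamma}$ in the parent's cell. Two given siblings are independent once that cell is fixed, so they share such a value with probability at most $q^{-\gamma}$. There are $O(1)$ pairs of siblings.
\end{proof}

From now on we condition on the cells of both trees, and assume that both systems are separated. The points $x_i^\pm,y_k^\pm$ are then independent, and each is uniform in the cell of its leaf.

\begin{lemma}\label{lem:selected}
There is an invertible $D\times D$ matrix $M$ over $\F$, depending only on the cells, such that $F_{\mathbf a}[\mathbf x,\mathbf y]=\mathbf u\cdot M\mathbf u'$, where
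\[
\mathbf u=\big(u(x_i^+)-u(x_i^-)\big)_i,\qquad\mathbf u'=\big(u'(y_k^+)-u'(y_k^-)\big)_k.
\]
\end{lemma}
\begin{proof}
Let $z_j(i)$ and $z'_j(k)$ be the labels in the two trees. By \eqref{eq:selected}, the formula holds with
\[
M_{ik}=\prod_j\big(z_j(i)+z'_j(k)\big)^{d_j-1}
=\sum_{e_1,\dots,e_8}\ \prod_j\binom{d_j-1}{e_j}z_j(i)^{e_j}z'_j(k)^{d_j-1-e_j}.
\]
This expresses $M$ as a product of three square matrices. The outer two are invertible by Lemma \ref{lem:vandermonde}. The middle one is diagonal, and its entries are products of binomial coefficients that are nonzero in $\F$.
\end{proof}

\subsection{The Other Terms via Rank}
Let $X^\flat$ and $Y^\flat$ be the unions of the leaf cells of the two trees. The rank of a function on $X^\flat\times Y^\flat$ means its rank as a matrix over $\F$. This is the least number of products $\phi(x)\phi'(y)$ of which it is a sum. Rank is therefore subadditive, and it is submultiplicative under pointwise products.

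\begin{lemma}\label{lem:rank}
The function $F-F_{\mathbf a}$ has rank at most $D/10$ on $X^\flat\times Y^\flat$.
\end{lemma}
\begin{proof}
Let $\mathbf b\neq\mathbf a$, and let $j$ be the largest index with $b_j\neq a_j$. We bound the rank of each factor of $F_{\mathbf b}$.

The product of the two $R$'s has rank at most $\rho$, as one sees by expanding it in monomials in $x$. By the binomial theorem, the $k$-th power factor has rank at most $d(k,b_k)$. So the factors with $k>j$ together have rank at most $d_{j+1}\cdots d_8\leq D/d_j$. By \eqref{eq:gap}, those with $k<j$ together have rank at most $d_j^{7/20}$.

It remains to treat the $j$-th factor. If $b_j>a_j$, its rank is at most $d_j^{1/20}$ by \eqref{eq:gap}. If $b_j<a_j$, then $\ell_{b_j}\in I_{a_j}\cup J_{a_j}$ by Lemma \ref{lem:live}(2). In at least one of the trees, $\ell_{b_j}$ is then constant on each cell at depth $j-1$. So it takes at most $d_1\cdots d_{j-1}\leq d_j^{7/20}$ values on $X^\flat$ or on $Y^\flat$. The matrix of the $j$-th factor has at most that many distinct rows, or at most that many distinct columns.

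In both cases $F_{\mathbf b}$ has rank at most
\[
\rho Dd_j^{-3/10}\leq\rho DK_0^{-1/4}=\frac{D}{10(2n)^8}.
\]
Sum over $\mathbf b$.
\end{proof}

\subsection{Combining the Terms}
By Lemma \ref{lem:rank}, there are $r\leq D/10$ and maps $\phi:X^\flat\to\F^r$ and $\phi':Y^\flat\to\F^r$ such that $(F-F_{\mathbf a})(x+y)=\phi(x)\cdot\phi'(y)$. They depend only on the cells. Put
\[
\mathbf v=\sum_i\big(\phi(x_i^+)-\phi(x_i^-)\big),\qquad\mathbf v'=\sum_k\big(\phi'(y_k^+)-\phi'(y_k^-)\big).
\]
Together with Lemma \ref{lem:selected}, this gives
\[
F[\mathbf x,\mathbf y]=(\mathbf u,\mathbf v)\cdot(M\mathbf u',\mathbf v'),
\]
a dot product of two independent random vectors in $\F^{D+r}$.

Each leaf cell of $\mathbf x$ is an $I^*$-cell, and the points of $X''$ are light for $R$. So the probability that $x_i^+\in X''$ and $u(x_i^+)$ has a given value is at most $q^{-4/5}$. Conditioning on the points $x_i^-$, we see that the probability that $1(\mathbf x)=1$ and $(\mathbf u,\mathbf v)$ has a given value is at most $q^{-4D/5}$. Since $M$ is invertible, the same holds for $1(\mathbf y)$ and $(M\mathbf u',\mathbf v')$. By Lemma \ref{lem:parseval}, the conditional average of $1(\mathbf x)1(\mathbf y)\psi(F[\mathbf x,\mathbf y])$ has modulus at most
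\[
q^{(D+r)/2-4D/5}\leq q^{-D/4}.
\]
Lemmas \ref{lem:moment} and \ref{lem:separated} now give $|\CB|^{4D^2}\ll q^{-\gamma}+q^{-D/4}$. As $D$ is bounded in terms of $\varepsilon$ alone, Theorem \ref{thm:poly} follows from \eqref{eq:reduction}.

\section{Proofs of the Remaining Theorems}

\subsection{Carries}
For a complex function $\phi$ on a finite abelian group, let $\|\phi\|_Z$ be the maximum of
\[
\big|\E_{a\in A}\E_{b\in B}\,\alpha_a\beta_b\,\phi(a+b)\big|
\]
over all sets with $|A|,|B|\geq Z$ and all coefficients with $|\alpha_a|,|\beta_b|\leq1$. We identify residues with their least nonnegative representatives.

\begin{lemma}\label{lem:carry}
The following hold with an absolute constant $C\geq3$.
\begin{enumerate}
\item Suppose $N_1,\dots,N_r\geq2$ and $N_1\cdots N_r\leq Q$. Define $\iota:\prod_i\Z/N_i\Z\to\Z/Q\Z$ by $\iota(s)=\sum_is_iN_1\cdots N_{i-1}$. Then $\|\phi\circ\iota\|_Z\leq\|\phi\|_Z\prod_i(C\log N_i)$.
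\item Let $\iota:\Z/p^m\Z\to\F_p^m$ send a residue to its digits in base $p$. Then $\|\phi\circ\iota\|_Z\leq\|\phi\|_Z(C\log p)^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (2) put $r=m$ and $N_i=p$, and let $a_i$ denote the digits of $a$. In both cases $\iota$ is injective, and
\[
\iota(a+b)=\iota(a)+\iota(b)+t_{\mathbf c}.
\]
Here $\mathbf c\in\{0,1\}^r$ records the positions at which the addition overflows, and $t_{\mathbf c}$ depends only on $\mathbf c$.

For fixed $\mathbf c$, the pairs with this pattern are described by $r$ conditions, the $i$-th of which places the integer $a_i+b_i$ in an interval. The Fourier expansion of such a condition modulo $2N_i$ has coefficients whose absolute values sum to $O(\log N_i)$. Each exponential in it is a function of $a$ times a function of $b$, and can be absorbed into $\alpha$ and $\beta$. What remains is an average of $\phi(x+y)$, with bounded coefficients, over $x\in\iota(A)$ and $y\in\iota(B)+t_{\mathbf c}$. Summing over the $2^r$ patterns proves the lemma.
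\end{proof}

\subsection{Proof of Theorems \ref{thm:extractor} and \ref{thm:cyclic}}
Apply Theorem \ref{thm:poly} with $\varepsilon/3$ in place of $\varepsilon$, obtaining a dimension $n$ and an exponent $\delta_0\leq1$. Put $\delta=\delta_0/(10n)$, and choose $0<c<1$ with $c\log(C/c)\leq4\delta$. We may assume that $N$ is large.

In case (a), let $p$ be the least prime exceeding $\log N$, and put $m=\lceil\log N/\log p\rceil$. Compose the two maps of Lemma \ref{lem:carry}, with $Q=p^m$, to obtain an injection $\iota:G\to\F_p^m$. The second map costs a factor $(C\log p)^m=N^{o(1)}$. Since $r\leq c\log N$, the inequality of arithmetic and geometric means shows that the first costs at most
\[
(Cr^{-1}\log N)^r\leq N^{c\log(C/c)}\leq N^{4\delta}.
\]
In case (b) we may assume $p\leq e^{1/c}$, because otherwise $m\leq c\log N$ and we are in case (a). Here we take $\iota$ to be the identity.

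In either case $p\ll\log N$ and $m\to\infty$ with $N$. Let $w$ be the least prime with $w\geq m/n$, and let $\F$ be the field of order $q=p^w$. Then $\F$ is admissible, and $N\leq q^n\leq N^3$. Using a basis of $\F$ over $\F_p$ and padding with zeros, regard $\F_p^m$ as a subgroup of $\F^n$. We have $N^\varepsilon\geq q^{\varepsilon n/3}$ and $q^{-\delta_0}\leq N^{-10\delta}$. So Theorem \ref{thm:poly} and Lemma \ref{lem:carry} give
\begin{equation}\label{eq:final}
\|\psi\circ F\circ\iota\|_{N^\varepsilon}\ll N^{-5\delta}
\end{equation}
for every nontrivial $\psi$.

Let $k$ be the largest integer with $p^k\leq N^{3\delta}$, so that $k\leq w$. Let $T(s)$ be the integer in $[0,p^k)$ whose digits in base $p$ are the first $k$ coordinates of $F(\iota(s))\in\F_p^w$. By \eqref{eq:final} and orthogonality, $T(a+b)$ takes each value with probability $p^{-k}+O(N^{-5\delta})$. Put $t=\lfloor\delta\log_2N\rfloor$, and let $\mathrm{Ext}(s)$ consist of the last $t$ binary digits of $T(s)$. The statistical distance of $\mathrm{Ext}(a+b)$ from uniform is
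\[
\ll p^kN^{-5\delta}+2^tp^{-k}\ll N^{-\delta}.
\]

The primes $p$ and $w$ are $O(\log N)$. The field $\F$ can therefore be constructed deterministically in time polynomial in $\log N$, by Shoup's algorithm \cite{Sh}. Evaluating $F$ takes $O(1)$ field operations. Hence $\mathrm{Ext}$ is explicit, and Theorem \ref{thm:extractor} is proved. For Theorem \ref{thm:cyclic}, take $G=\Z/N\Z$ and $f(s)=(-1)^{T(s)}$.

\end{document}
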